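\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\bbr}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\TV}{TV}
\DeclareMathOperator*{\osc}{osc}

\title[Implosion and cavitation in one dimension]{Implosion, cavitation and non-existence of bounded entropy solutions for one-dimensional gas dynamics with small data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the amplitude of entropy solutions to the $3\times3$ Euler system of a polytropic gas in one space dimension. For every $\gamma>1$, we construct continuous initial data, arbitrarily close in $L^\infty$ to a given constant state, whose solution stays free of shocks and reaches infinite density, temperature and velocity in finite time. The same construction gives the formation of vacuum in finite time. The initial velocity and pressure are Lipschitz with small total variation, and the initial entropy is smooth except at one point. By the relative entropy method, these solutions are unique among all bounded entropy solutions. As an application, we show that a generic continuous datum has no bounded entropy solution, even locally in space and time. In particular, the Glimm--Lax theory for small $L^\infty$ data does not extend to the full Euler system.
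\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this paper, we prove that an arbitrarily small disturbance of a gas at rest can blow up in amplitude in one space dimension. Consider the full Euler system
\begin{equation}\label{euler}
\begin{aligned}
&\partial_t\rho+\partial_x(\rho u)=0,\\
&\partial_t(\rho u)+\partial_x(\rho u^2+p)=0,\\
&\partial_t(\rho E)+\partial_x(\rho Eu+pu)=0,
\end{aligned}
\qquad p=\rho\theta,\quad E=\frac{u^2}{2}+\frac{\theta}{\gamma-1},
\end{equation}
where $\gamma>1$, together with the entropy inequality
\begin{equation}\label{entropy}
\partial_t(\rho s)+\partial_x(\rho su)\ge0,\qquad s=\frac{\log\theta}{\gamma-1}-\log\rho .
\end{equation}

For scalar conservation laws, bounded data give bounded solutions by the maximum principle. For genuinely nonlinear $2\times2$ systems, Glimm and Lax \cite{GL} constructed global bounded entropy solutions for data which are only small in $L^\infty$ (see also \cite{BCM}). For isentropic gas dynamics, invariant regions and compensated compactness give the same conclusion without smallness \cite{DiPerna83,LPS}.

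For systems of three or more equations, Glimm's theorem \cite{Glimm} requires small total variation. Temple and Young \cite{TY} treated \eqref{euler} on long time intervals for data of large variation, with an amplitude which is small depending on that variation. Blow-up in $L^\infty$ is known for specially designed $3\times3$ systems, see Jenssen \cite{Jenssen} and Baiti and Jenssen \cite{BJ}. Joly, M\'etivier and Rauch \cite{JMR} showed that resonance can amplify small solutions of certain $3\times3$ systems by arbitrarily large factors. These examples do not concern gas dynamics. The known implosions of a gas, from Guderley \cite{Guderley} to Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS}, rely on geometric focusing in several dimensions.

For \eqref{euler} itself, the available estimates point to boundedness. Chen, Young and Zhang \cite{CYZ} bounded the density and velocity of classical solutions in terms of the total variation of $s$. Lower bounds on the density of shock-free flows were obtained by Lin \cite{Lin} in the isentropic case, and by Chen \cite{Chen} for smooth non-isentropic flows. To our knowledge, it has remained open whether the amplitude of a solution of \eqref{euler} is controlled by that of its data, and whether bounded data, even small ones, have a bounded entropy solution. Existence for arbitrary bounded data is the first open problem of the survey \cite{Feireisl}.

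The question also underlies the relative entropy theory of shocks. The contraction criteria of Kang and Vasseur \cite{KV}, and the weak-BV stability theorems \cite{CKV,CV} which followed, are stated for bounded entropy solutions. As noted in \cite{KV}, the existence of such solutions for general data has to be assumed when there are three or more equations.

\vskip0.1cm
The aim of this article is to answer these questions in the negative. We obtain two results, for every $\gamma>1$.

First, in any $L^\infty$ neighborhood of any constant state, we find continuous data whose solution is free of shocks for $t<1$ and satisfies $\rho,\theta,p,|u|\to\infty$ along a particle path as $t\to1$. We also find such data for which $\rho,\theta,p\to0$ (Theorem \ref{thm-main}). The initial velocity and pressure are Lipschitz with small total variation. The perturbation of the entropy is smooth except at one point, and belongs to $W^{\nu,1}$ for all $\nu<1$. Every bounded entropy solution with these data coincides with ours.

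Second, we show that a generic continuous datum, in the sense of Baire, has no bounded entropy solution on any rectangle $[0,\tau)\times I$ (Theorem \ref{thm-generic}). No trace property, bound on the variation, or absence of vacuum is assumed for the competing solutions. Moreover, there is no $L^\infty$ estimate even for smooth data which are small in $C^k$ (Corollary \ref{cor}).

\vskip0.1cm
The mechanism is the multiple reflection of sound by variations of the entropy. A smooth layer with arbitrarily small entropy contrast can turn a weak compression of size $\delta$ into an echo whose peak exceeds $K\delta$, with $K$ as large as we wish and with either sign. We place infinitely many such layers side by side, each much thinner than the previous one. We send a compression to each layer at the moment when the peak of the previous echo passes through it. The peaks add up without bound, while the compressions are summable. Since a compression spreads out backward in time, all of them come from one Lipschitz initial profile. The process ends before any wave has time to break. This is important for non-existence, because one cannot count on uniqueness in $L^\infty$ for discontinuous solutions, even in one dimension \cite{Krupa,LP}.

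The idea that a layered medium can focus a plane wave goes back to Zababakhin \cite{Zab}, who considered strong shocks in a self-similar stack of heavy and light materials. For linear waves, the role of the total variation of the coefficient in pointwise estimates is studied by Beli, Ignat and Zuazua \cite{BIZ}. We also use two known tools: the Riccati equations of Lax \cite{Lax}, and the construction of shock-free flows by evolution in the space variable, as in Chen and Young \cite{CY}.

\vskip0.1cm
The paper is organized as follows. Section \ref{sec-pre} contains the framework and the relative entropy estimate. In Section \ref{sec-layer}, we construct the amplifying layers. In Section \ref{sec-blow}, we assemble them and prove implosion and cavitation. Section \ref{sec-non} is devoted to non-existence. The relative entropy estimate is proved in the Appendix.

\section{Preliminaries}\label{sec-pre}

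\subsection{General framework}
We write $U=(\rho,u,\theta)$, and denote by $\mathcal V=(0,\infty)\times\bbr\times(0,\infty)$ the set of non-vacuum states. Initial data $U_0$ always take values in a compact subset of $\mathcal V$.

\begin{definition}
Let $I$ be an open interval and $\tau,M>0$. We say that $U$ is an entropy solution on $[0,\tau)\times I$, bounded by $M$, if
\[
0\le\rho\le M,\qquad |u|\le M,\qquad 0<\theta\le M,\qquad \rho s\in L^1_{loc}([0,\tau)\times I),
\]
and if \eqref{euler}--\eqref{entropy} hold with initial datum $U_0$, against test functions compactly supported in $[0,\tau)\times I$. Here $\rho s=0$ where $\rho=0$.
\end{definition}

The mass coordinate of such a solution, when $0\in I$, is the Lipschitz function $m(t,x)$ given by
\begin{equation}\label{mass}
\partial_xm=\rho,\qquad \partial_tm=-\rho u,\qquad m(0,x)=\int_0^x\rho_0 .
\end{equation}
We construct our solutions as functions of $(t,m)$, with specific volume $v=1/\rho$ and $p=e^{(\gamma-1)s}v^{-\gamma}$.

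\begin{definition}
A shock-free solution on $[0,T)$ consists of a bounded continuous function $s(m)$ and of functions $u(t,m)$, $p(t,m)$ with the following properties. For each $T'<T$, the functions $u$ and $\log p$ are bounded and Lipschitz on $[0,T']\times\bbr$, and
\begin{equation}\label{lag}
v_t=u_m,\qquad u_t+p_m=0\qquad\mbox{a.e.}
\end{equation}
\end{definition}

A shock-free solution also satisfies $E_t+(pu)_m=0$. The change of variables $dx=v\,dm+u\,dt$ is bi-Lipschitz on $[0,T']\times\bbr$, and turns it into a bounded entropy solution on that strip (see \cite{Wagner}).

The system is invariant under the dilations $U(t,x)\mapsto U(t/\lambda,x/\lambda)$, under Galilean transformations, and under $(\rho,u,\theta)(t,x)\mapsto(\lambda\rho,\mu u,\mu^2\theta)(\mu t,x)$. Thus we may normalize a given constant state $\bar U$ so that $\bar u=0$ and its sound speed is $\bar c=(\gamma-1)/2$.

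\subsection{Acoustic variables}
With this normalization, we set
\[
N=\frac{\gamma+1}{\gamma-1},\qquad r=\Big(\frac p{\bar p}\Big)^{\frac{\gamma-1}{2\gamma}},\qquad B=\frac{\gamma-1}{4\gamma}(s-\bar s),\qquad dy=\frac{e^{2B}}{\bar\rho\bar c}\,dm .
\]
Then
\begin{equation}\label{phys}
\rho=\bar\rho\,e^{-4B}r^{\frac2{\gamma-1}},\qquad \theta=\bar\theta\,e^{4B}r^2,\qquad dp=\bar\rho\bar c\,r^Ndr,
\end{equation}
and \eqref{lag} becomes
\begin{equation}\label{ur}
u_t+e^{2B}r^Nr_y=0,\qquad e^{2B}r_t+r^Nu_y=0,\qquad B=B(y).
\end{equation}
We write $V=(u,r)$. Every constant $V$ with $r>0$ is a solution. If $V$ solves \eqref{ur}, then
\begin{equation}\label{scale}
r_*^{-1}\big(V(t_*+\ell r_*^{-N}t,\ y_\circ+\ell y)-(u_*,0)\big)
\end{equation}
solves \eqref{ur} with the profile $B(y_\circ+\ell y)$, for any $r_*,\ell>0$ and $t_*,y_\circ,u_*\in\bbr$.

When $B$ is smooth, the variables
\[
F=e^B(r-1)+e^{-B}u,\qquad G=e^B(r-1)-e^{-B}u
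\]
put \eqref{ur} in the diagonal form
\begin{equation}\label{FG}
r^{-N}F_t+F_y=B'G,\qquad r^{-N}G_t-G_y=-B'F,\qquad r=1+\tfrac12e^{-B}(F+G).
\end{equation}
Thus $F$ travels to the right and $G$ to the left, with speed $r^N$.

We use the classical theory of such systems \cite{LY}. The Cauchy problem, and the mixed problem in which the incoming variable is prescribed on a non-characteristic boundary, have a unique local $C^1$ solution for compatible $C^1$ data. It has finite speed of propagation, and it is smooth if the data are smooth and compatible to all orders. It continues as long as its $C^1$ norm is bounded and $r$ stays away from zero. Since $r>0$, this holds with either $t$ or $-y$ as the evolution variable. The $C^1$ norm is the largest of the sup norms of the components and their first derivatives.

\subsection{Relative entropy}
Let $\Phi(z)=z-1-\log z$. For two states $U,\hat U\in\mathcal V$, we use the relative entropy per unit mass, weighted by the temperature $\hat\theta$:
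\[
\eta(U|\hat U)=\frac{(u-\hat u)^2}2+\frac{\hat\theta}{\gamma-1}\Phi\Big(\frac\theta{\hat\theta}\Big)+\hat\theta\,\Phi\Big(\frac v{\hat v}\Big).
\]
It is nonnegative and vanishes only for $U=\hat U$. The following lemma is a version of the weak-strong stability of Dafermos \cite{Dafermos} and DiPerna \cite{DiPerna79}. As in the work of Chen and Frid \cite{CF} on contact discontinuities, the comparison is made at equal mass coordinate, so that no derivative of $\hat s$ appears.

Fix a smooth nondecreasing function $\omega$ which is zero on $(-\infty,0]$ and positive on $(0,\infty)$.

\begin{lemma}\label{lem-rel}
Let $\hat U(t,m)$ be a shock-free solution on $[0,T)$, and let $0<T'<T$ and $M>0$. There are constants $\Lambda$ and $C$ with the following property, where $\Lambda$ depends only on $\gamma$, $M$ and the range of $\hat U$ on $[0,T']\times\bbr$.

Let $U$ be an entropy solution on $[0,\tau)\times I$ bounded by $M$, with $\tau>T'$ and $0\in I$. Let $L>0$ be such that $\{x\in I:|m(0,x)|\le L\}$ is compact and at distance greater than $MT'$ from $\bbr\setminus I$. Set $\chi(t,m)=\omega(L-\Lambda t-m)\,\omega(L-\Lambda t+m)$ and
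\[
\mathcal E(t)=\int_I\chi\,\Big(\rho\,\eta(U|\hat U)\mathbf 1_{\{\rho>0\}}+\hat p\,\mathbf 1_{\{\rho=0\}}\Big)dx,
\]
where $\chi$ and $\hat U$ are evaluated at $(t,m(t,x))$. Then $\mathcal E(t)\le C\mathcal E(0)$ for a.e. $t<T'$.
\end{lemma}

The proof is given in the Appendix.

\section{Amplification of sound by an entropy layer}\label{sec-layer}

In this section, we construct layers of small contrast with an arbitrarily large echo. We treat linear acoustics first, and then weak nonlinear waves.

\subsection{The linear echo}
For $B\in C_c^\infty((0,1))$, the linearization of \eqref{FG} at $V=(0,1)$ is
\begin{equation}\label{lin}
F_t+F_y=B'G,\qquad G_t-G_y=-B'F .
\end{equation}
On a bounded time interval, integration along the characteristics and Gronwall's lemma bound the sup norm of a solution by a constant $C(B)$ times the sup norm of the data and of any source term. We call this the linear estimate.

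We send a unit step into the half-line $y>0$, initially at rest. That is, $F(t,0)=1$ for $t>0$. The solution vanishes for $t<y$. On the triangle $D=\{0\le y\le t\le2-y\}$, it is the continuous solution of
\begin{equation}\label{volterra}
\begin{aligned}
F(t,y)&=1+\int_0^yB'(z)\,G(t-y+z,z)\,dz,\\
G(t,y)&=-\int_y^{(t+y)/2}B'(z)\,F(t+y-z,z)\,dz .
\end{aligned}
\end{equation}
In particular, $(F,G)=(1,0)$ on the front $t=y$. We define the echo by $R_B(t)=G(t,0)$ for $0\le t\le2$. Note that $R_{-B}=-R_B$.

\begin{theorem}\label{thm-echo}
For any $\eps,K>0$, there is $B\in C_c^\infty((0,1))$ such that $\|B\|_{L^\infty}\le\eps$ and $R_B(2)\ge K$.
\end{theorem}

\begin{proof}
{\bf Step A} (A nonzero echo): Let $B$ be smooth, supported in $[\frac15,\frac45]$, and equal to $1$ on $[\frac3{10},\frac7{10}]$. For small $\mu$, we solve \eqref{volterra} for the profile $\mu B$ by a Neumann series:
\[
F=1+\mu^2F_2+O(\mu^4),\qquad G=\mu G_1+\mu^3G_3+O(\mu^5).
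\]
We have $G_1(t,y)=B(y)-B(\frac{t+y}2)$, so $G_1(2,0)=0$. Next,
\[
F_2(2-y,y)=\frac{B(y)^2}2-\int_0^yB'(z)B(1-y+z)\,dz .
\]
Since $\int_0^1B'B^2=0$, we get
\[
G_3(2,0)=\iint_{0<z<y<1}B'(y)B'(z)B(1-y+z)\,dz\,dy .
\]
The function $B'$ is supported in $[\frac15,\frac3{10}]\cup[\frac7{10},\frac45]$. If $y$ and $z$ lie in the same interval, then $1-y+z\ge\frac9{10}$ and the integrand vanishes. Otherwise $1-y+z\in[\frac25,\frac35]$, where $B=1$. Hence $G_3(2,0)=-1$ and
\[
R_{\mu B}(2)=-\mu^3+O(\mu^5).
\]
Taking $\mu<0$ small, we obtain a profile $A$ with $\|A\|_{L^\infty}\le\eps$ and $R_A(2)>0$.

\smallskip
{\bf Step B} (Echoes from separated scales add up): For any $B\in C_c^\infty((0,1))$, let
\[
B^\ell(y)=B(y)+A\Big(\frac{y-1+\ell}\ell\Big),
\]
where $\ell$ is so small that $B$ is supported in $(0,1-\ell)$. We claim that
\begin{equation}\label{add}
R_{B^\ell}(2)\to R_B(2)+R_A(2)\qquad\mbox{as }\ell\to0 .
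\end{equation}
Let $(F,G)$, $(F^\ell,G^\ell)$ and $(F^A,G^A)$ be the solutions of \eqref{volterra} for $B$, $B^\ell$ and $A$. Put $\Gamma=\sup_D|G^\ell-G|$. The constants below depend only on $A$ and $B$.

The first two solutions coincide for $t+y\le2-2\ell$. A characteristic $t-y=$ const crosses the remaining strip over a $y$-interval of length at most $\ell$. Thus
\begin{equation}\label{Fdiff}
|F^\ell-F|\le C\ell\Gamma\qquad\mbox{on }D\cap\{y\le1-\ell\}.
\end{equation}
The small triangle $D_\ell=D\cap\{y\ge1-\ell\}$ shrinks to the point $(1,1)$, where $F=1$. So $F^\ell=1+o(1)+O(\ell\Gamma)$ on its side $y=1-\ell$. Rescaling $D_\ell$ to $D$ and using the linear estimate for $A$, we find
\begin{equation}\label{small}
G^\ell(t,y)=G^A\Big(\frac{t-1+\ell}\ell,\frac{y-1+\ell}\ell\Big)+o(1)+O(\ell\Gamma)\qquad\mbox{on }D_\ell,
\end{equation}
while $G=0$ on $D_\ell$. In the rest of the strip, \eqref{volterra} and \eqref{Fdiff} give
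\begin{equation}\label{back}
(G^\ell-G)(t,y)=G^\ell(t+y-1+\ell,\,1-\ell)+O(\ell\Gamma).
\end{equation}
Therefore $\Gamma\le C+C\ell\Gamma$, and $\Gamma$ is bounded as $\ell\to0$. Now \eqref{add} follows from \eqref{back} at $(t,y)=(2,0)$ and \eqref{small} at $(1+\ell,1-\ell)$.

\smallskip
{\bf Step C} (Conclusion): The two terms of $B^\ell$ have disjoint supports, so $\|B\|_{L^\infty}\le\eps$ implies $\|B^\ell\|_{L^\infty}\le\eps$. Starting from $B=0$, we apply Step B finitely many times, and gain at least $R_A(2)/2$ each time.
\end{proof}

\subsection{The nonlinear echo}
From now on, we fix a sign $\kappa\in\{1,-1\}$. The choice $\kappa=1$ will give implosion, and $\kappa=-1$ will give cavitation. In both cases the incoming wave is a compression.

\begin{lemma}\label{lem-stage}
For any $\eps\in(0,\frac14)$ and $K>0$, there exist $\delta\in(0,\eps)$, a profile $B\in C_c^\infty((0,1))$ with $\|B\|_{L^\infty}\le\eps$, and a smooth nondecreasing $H:[0,3]\to[0,1]$, verifying the following property. For any smooth solution $W$ of \eqref{ur} on $\mathcal R=[0,3]\times[0,7]$ with $\|W-(0,1)\|_{C^1}\le\delta^2$, there is a smooth solution $V$ on $\mathcal R$ such that
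\begin{itemize}
\item[(i)] $V=W$ near $t=0$ and for $y\ge2t$;
\item[(ii)] $F_V(t,0)=F_W(t,0)+2\delta H(t)$;
\item[(iii)] $\|V-(0,1)\|_{C^1}\le\eps$;
\item[(iv)] $\kappa\,(r_V(2,0)-1)\ge K\delta$.
\end{itemize}
\end{lemma}

\begin{proof}
By Theorem \ref{thm-echo} and $R_{-B}=-R_B$, we choose $B$ with $\kappa R_B(2)\ge K+3$. We choose $H$ equal to $0$ near $t=0$ and to $1$ after a short time, so that, by the continuity of $R_B$,
\[
\kappa\Big(1+\int_0^2H'(t)R_B(2-t)\,dt\Big)\ge K+1 .
\]
Let $(F^0,G^0)$ solve \eqref{lin} with zero initial data and $F^0(t,0)=H(t)$. It is the convolution in time of $H'$ with the step solution. Hence $\kappa(F^0+G^0)(2,0)\ge K+1$.

Let $V$ solve \eqref{FG} with the initial data of $W$, with (ii) at $y=0$, and with $G_V=G_W$ at $y=7$. These data are compatible to all orders. The derivatives $(F_t,G_t)$ satisfy the differential equations in \eqref{FG} with the additional source $Nr^{-N-1}r_t\,(F_t,G_t)$. As long as $\frac12\le r^N\le2$ and $|r_t|\le1$, integration along the characteristics and Gronwall's lemma give
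\[
|F|+|G|+|F_t|+|G_t|\le C\delta,
\]
where $C$ depends only on $\gamma,B,H$. The same bound for $F_y,G_y$ follows from the equations. For small $\delta$, the solution therefore exists on $\mathcal R$ and satisfies (iii). Uniqueness and finite speed of propagation give (i).

Finally, $(F,G)-2\delta(F^0,G^0)$ solves \eqref{lin} with data of size $O(\delta^2)$ and source $(1-r^{-N})(F_t,G_t)=O(\delta^2)$. By the linear estimate,
\[
r_V(2,0)-1=\delta\,(F^0+G^0)(2,0)+O(\delta^2),
\]
which gives (iv) for small $\delta$.
\end{proof}

\section{On the blow-up of shock-free solutions}\label{sec-blow}

\subsection{Structural lemmas}
We need two lemmas, in both of which we solve the equations from right to left. The first one says that a thin layer is transparent to a given smooth signal, however large the variation of its profile is.

\begin{lemma}\label{lem-thin}
Let $A\in C_c^\infty((0,1))$ and $0<t'<t''$. Let $V^\circ(t)$ be smooth on $[0,t'']$ with $r>0$, and constant near $t=0$. For small $\ell>0$, the system \eqref{ur} with $B(y)=A(y/\ell)$ has a smooth solution $V$ on $[0,t']\times[0,\ell]$ with $V(\cdot,\ell)=V^\circ$, and
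\[
\sup_{0\le y\le\ell}\|V(\cdot,y)-V^\circ\|_{C^1([0,t'])}\le C\ell,\qquad |V_y|\le C,
\]
where $C$ is independent of $\ell$. The characteristics cross the layer in a time at most $C\ell$.
\end{lemma}

\begin{proof}
We extend $V^\circ|_{[0,t']}$ smoothly to $\bbr$, so that it agrees with $V^\circ$ slightly beyond $t'$, is constant for $t\le0$ and for large $t$, and has $r>0$. With $Y=y/\ell$, the system \eqref{FG} reads
\[
F_Y+\ell r^{-N}F_t=A'G,\qquad G_Y-\ell r^{-N}G_t=A'F .
\]
We solve it from $Y=1$ to $Y=0$. Assume, on a subinterval, that $\frac12\min r^\circ\le r\le2\max r^\circ$ and $\ell(|F_t|+|G_t|)\le1$. We differentiate once and twice in $t$, and integrate along the characteristics. At each order the equations are linear in the highest derivatives, with bounded coefficients. So $F$, $G$ and their first two $t$-derivatives are bounded independently of $\ell$. By \eqref{ur},
\[
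r_Y=-\ell e^{-2A}r^{-N}u_t,\qquad u_Y=-\ell e^{2A}r^{-N}r_t,
\]
so that $V_Y$ and $V_{tY}$ are $O(\ell)$. For small $\ell$, this improves both assumptions, and the lemma follows.
\end{proof}

The second lemma says that a compressive signal, however steep, is produced by Lipschitz initial data in an isentropic gas. The outgoing signal may be unbounded.

\begin{lemma}\label{lem-left}
There is $\eps_0=\eps_0(\gamma)>0$ such that the following holds for $0<\eps'\le\eps_0$ and $T\in(2,3]$. Let $\varphi,\psi\in C^1([0,T))$, with $\varrho:=1+\frac12(\varphi+\psi)>0$, satisfy
\begin{itemize}
\item[$(\mathcal H1)$] $\varphi=\psi=0$ near $t=0$, $\ \|(\varphi,\psi)\|_{C^1([0,2])}\le\eps'$, and $\varphi'\ge0$ on $[2,T)$;
\item[$(\mathcal H2)$] $\osc_{[t,T)}\varphi\le\eps'\min(1,\varrho(t))$ and $(T-t)|\psi'(t)|\le\eps'\varrho(t)$ for all $t<T$;
\item[$(\mathcal H3)$] $\int_0^T(\sup_{[0,t]}\varrho)^N\,dt<\infty$.
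\end{itemize}
Then \eqref{FG} with $B=0$ has a solution on $[0,T)\times(-\infty,0]$ with $(F,G)(t,0)=(\varphi,\psi)(t)$. The functions $u$ and $\log r$ are bounded and Lipschitz for $t\le T'$, for each $T'<T$. At $t=0$, we have $G=0$, and $F$ has compact support with $|F|\le\eps'$ and $\TV F\le4\eps'$.
\end{lemma}

\begin{proof}
{\bf Step A} (Truncation): For $T_1\in(2,T)$, let $\zeta\in C^1([0,T])$ satisfy $\zeta(t)=t$ for $t\le T_1$, $0\le\zeta'\le1$, and $\zeta'=0$ near $T$. We replace $\varphi,\psi,\varrho$ by their compositions with $\zeta$. Since $\zeta(t)\le t$, the hypotheses still hold with the same constants, and the integral in $(\mathcal H3)$ does not increase.

We solve \eqref{FG} in the strip $0\le t\le T$, with $-y$ as the evolution variable. The data are $(\varphi,\psi)$ at $y=0$, and the incoming variables are prescribed by $G=0$ on $t=0$ and $F=\varphi(T)$ on $t=T$. These data are $C^1$ compatible.

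\smallskip
{\bf Step B} (A priori bounds): Consider a point $(t,y)$. Its right-going characteristic leaves the half-strip at a time $t_+\ge t$, and its left-going characteristic entered it at a time $t_-\le t$. Since $B=0$, we have $F=\varphi(t_+)$ and $G=\psi(t_-)$. By $(\mathcal H2)$,
\begin{equation}\label{range}
r=\varrho(t_-)+\tfrac12\big(\varphi(t_+)-\varphi(t_-)\big)\in\big[\tfrac12\varrho(t_-),\,2\varrho(t_-)\big].
\end{equation}

Let $D_\pm=\partial_t\pm r^N\partial_y$. We have $D_+F_t=\frac N{2r}(F_t+G_t)F_t$ and $D_+r=G_t$, and likewise for $D_-$ with $F$ and $G$ exchanged. Thus $P=r^{-N/2}F_t$ and $Q=r^{-N/2}G_t$ satisfy Lax's equations
\[
D_+P=kP^2,\qquad D_-Q=kQ^2,\qquad k=\tfrac N2r^{N/2-1}>0 .
\]
Integrating along the characteristics, we get
\begin{equation}\label{riccati}
P(t,y)=\frac{P_+}{1+P_+\int_t^{t_+}k},\qquad Q(t,y)=\frac{Q_-}{1-Q_-\int_{t_-}^tk},
\end{equation}
where $P_+=(\varrho^{-N/2}\varphi')(t_+)$ and $Q_-=(\varrho^{-N/2}\psi')(t_-)$. This includes the characteristics which meet $t=T$ or $t=0$, for which $P_+=0$ or $Q_-=0$, respectively.

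The time $t_-$ is constant on a left-going characteristic. So \eqref{range} and $(\mathcal H2)$ give
\[
|Q_-|\int_{t_-}^tk\le C\,\frac{(T-t_-)|\psi'(t_-)|}{\varrho(t_-)}\le C\eps'\le\frac12,
\]
and $|Q|\le2|Q_-|$. If $t_+\le2$, then $(\mathcal H1)$ and \eqref{range} give in the same way $|P|\le2|P_+|$. If $t_+\ge2$, then $P_+\ge0$, and
\begin{equation}\label{Pbound}
0\le P\le\min\Big\{P_+,\ \Big(\int_t^{t_+}k\Big)^{-1}\Big\}.
\end{equation}
Hence the truncated problem has a $C^1$ solution for all $y\le0$.

\smallskip
{\bf Step C} (Removing the truncation): Fix $T'<T''<T$ with $T''>2$, and let $T_1>T''$. By \eqref{range}, for $t\le T''$, the function $r$ stays in a compact subset of $(0,\infty)$ independent of $T_1$. For $t\le T'$, the bound on $Q$ is independent of $T_1$, since $t_-\le T'$. The same is true for $P$ if $t_+\le T''$. If $t_+>T''$, we use $\int_t^{t_+}k\ge\int_{T'}^{T''}k$ in \eqref{Pbound}. Therefore the solutions are uniformly Lipschitz for $t\le T'$. As $T_1\to T$, a subsequence converges locally uniformly to a solution on $[0,T)\times(-\infty,0]$ with the required traces.

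At $t=0$, we have $G=0$ and $|F|\le\eps'$. Since $t_+$ is monotone in $y$, we also have $\TV F\le\TV\varphi\le3\eps'$. By \eqref{range} and $(\mathcal H3)$, all characteristics travel a distance less than some fixed $L$ before time $T$. So $(F,G)=(\varphi(T-),0)$ for $y\le-L$. Far to the left, we connect this state to $(0,0)$ by a smooth monotone simple wave with $G=0$. We choose it so flat and so far away that it stays smooth, and does not reach $y=-L$, before time $T$. This adds at most $\eps'$ to the total variation.
\end{proof}

\subsection{Main result}

\begin{theorem}\label{thm-main}
Let $\gamma>1$, $\bar U\in\mathcal V$, $\eps>0$ and $\kappa\in\{1,-1\}$. There is a continuous datum $U_0$, equal to $\bar U$ outside a compact set, such that
\begin{itemize}
\item $\|U_0-\bar U\|_{L^\infty}\le\eps$;
\item $u_0$ and $p_0$ are Lipschitz, with $\TV u_0+\TV p_0\le\eps$;
\item $s_0\in C^\infty(\bbr\setminus\{0\})$, and $s_0-\bar s\in W^{\nu,1}(\bbr)$ for all $0<\nu<1$,
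\end{itemize}
and the following statements hold.
\begin{itemize}
\item[(1)] The system \eqref{euler} has a shock-free solution $\hat U$ on $[0,1)$ with datum $U_0$.
\item[(2)] The particle path issuing from $x=0$ has a finite limit as $t\to1$, and along it,
\[
\hat\rho,\ \hat\theta,\ \hat p,\ |\hat u|\to\infty\quad\mbox{if }\kappa=1,\qquad\quad \hat\rho,\ \hat\theta,\ \hat p\to0\quad\mbox{if }\kappa=-1 .
\]
\item[(3)] Any bounded entropy solution on $[0,\tau)\times\bbr$ with datum $U_0$ coincides with $\hat U$ for $t<\min(\tau,1)$. In particular, if $\kappa=1$, there is no bounded entropy solution on $[0,1)\times\bbr$.
\end{itemize}
\end{theorem}

\begin{proof}
We normalize $\bar U$ as in Section \ref{sec-pre}, and assume that $\eps$ is small. It is enough to obtain the bounds with $C\eps$ in place of $\eps$, where $C$ depends only on $\gamma$ and $\bar U$. We will find a blow-up time $T\in(2,3)$, which is then brought to $1$ by a dilation.

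For each integer $n\ge0$, let $(\delta_n,B_n,H_n)$ be given by Lemma \ref{lem-stage}, with $\eps/(n+1)$ in place of $\eps$ and with $K=K_n:=4^n/\eps$.

\smallskip
{\bf Step A} (Stacking the layers): We construct numbers $t_j$, $\sigma_j>0$ and $y_j$, a smooth profile $B$ on $[y_j,\infty)$ which vanishes near $y_j$, and a smooth solution $V_j$ of \eqref{ur} on $[0,t_j+\sigma_j]\times[y_j,\infty)$, such that
\begin{equation}\label{ind}
\begin{aligned}
&V_j=(0,1)\quad\mbox{for }t\le\tfrac12+2^{-j-1}\mbox{ and for large }y,\\
&\partial_tF_{V_j}(t,y_j)>0\quad\mbox{for }2\le t\le t_j+\sigma_j .
\end{aligned}
\end{equation}
We start with $t_0=2$, $\sigma_0=1$, $y_0=0$ and $B=0$. We take for $V_0$ a smooth simple wave with $G=0$, at rest for $t\le1$. Its boundary value $F(\cdot,0)$ has positive derivative on $[2,3]$ and $C^1$ norm at most $\eps$.

Suppose that $V_j$ is known. We put
\[
(u_j,r_j)=V_j(t_j,y_j),\qquad n_j=\big\lfloor\kappa\log_2(r_j/r_0)\big\rfloor,
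\]
\[
d_j=\delta_{n_j}r_j,\qquad e_j=2^{-j-2}\min\{\eps,d_0,\dots,d_j\}.
\]
Here $n_j\ge0$, because $\kappa r_j$ is increasing in $j$ by \eqref{gain} below. For a small $\ell_j>0$, we set
\[
\tau_j=\ell_jr_j^{-N},\qquad y_{j+1}=y_j-\ell_j,\qquad B(y)=B_{n_j}\Big(\frac{y-y_{j+1}}{\ell_j}\Big)\quad\mbox{on }[y_{j+1},y_j].
\]
By Lemma \ref{lem-thin}, $V_j$ extends across the new layer to a solution $W_j$ on $[0,t_j+\sigma_j/2]\times[y_{j+1},\infty)$. It is smooth across the non-characteristic line $y=y_j$. We fix $\ell_j$ so small that:
\begin{itemize}
\item[(a)] $\tau_j\le\sigma_j/8$ and $\ell_j\le(2+\TV B_{n_j})^{-(j+1)^2}$;
\item[(b)] $\|W_j(\cdot,y)-V_j(\cdot,y_j)\|_{C^1([0,t_j])}\le e_j$ for $y_{j+1}\le y\le y_j$;
\item[(c)] $W_j=(0,1)$ for $t\le\frac12+2^{-j-2}$, and $\partial_tF_{W_j}(\cdot,y_{j+1})>0$ on $[2,t_j+\sigma_j/2]$;
\item[(d)] $B=0$ on $[y_j,y_j+6\ell_j]$, and the function
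\[
W(t,y)=r_j^{-1}\big(W_j(t_j+\tau_jt,\ y_{j+1}+\ell_jy)-(u_j,0)\big)
\]
satisfies $\|W-(0,1)\|_{C^1(\mathcal R)}\le\delta_{n_j}^2$.
\end{itemize}
Conditions (b) and (c) follow from Lemma \ref{lem-thin} and \eqref{ind}. The norm in (d) is $O(\ell_j)$, since the first derivatives of $W_j$ are bounded independently of $\ell_j$.

By \eqref{scale}, $W$ solves \eqref{ur} with the profile $B_{n_j}$. We replace it by the solution of Lemma \ref{lem-stage}, scale back, and keep $W_j$ elsewhere. By (i), this defines a smooth solution $V_{j+1}$ on $[0,t_j+3\tau_j]\times[y_{j+1},\infty)$. We set
\[
t_{j+1}=t_j+2\tau_j,\qquad \sigma_{j+1}=\tau_j .
\]
Then \eqref{ind} holds for $j+1$, by (c), (ii) and $H_{n_j}'\ge0$. Moreover, (iii) and (iv) give
\begin{equation}\label{gain}
K_{n_j}d_j\le\kappa\,(r_{j+1}-r_j)\le\eps r_j .
\end{equation}
This completes the induction.

\smallskip
{\bf Step B} (The echoes diverge and the compressions are summable): By (a), $\tau_{j+1}\le\tau_j/8$ and $\sum\ell_j<\infty$. Thus $y_j\downarrow y_*>-\infty$ and $t_j\uparrow T\in(2,3)$, with
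\begin{equation}\label{time}
T-t_j\le3\tau_j .
\end{equation}
As long as $n_j=n$, each step increases $\kappa\log r_j$ by at least $K_n\delta_n/2$, by \eqref{gain}. So each value of $n$ is used finitely many times, and
\begin{equation}\label{diverge}
n_j\to\infty,\qquad r_j^\kappa\to\infty .
\end{equation}
The sequence $r_j$ is monotone. Summing \eqref{gain} over the steps with $n_j=n$, we get $K_n\sum_{n_j=n}d_j\le C2^{\kappa n}$. Hence
\begin{equation}\label{cost}
\sum_{i\ge j}d_i\le C\eps\sum_{n\ge n_j}2^{(\kappa-2)n}\le C\eps\min(1,r_j).
\end{equation}

\smallskip
{\bf Step C} (The solution for $y\ge y_*$): Since $V_{j+1}=V_j$ on $[0,t_j]\times[y_j,\infty)$, the restrictions of the $V_j$ to these sets define a smooth solution $V$ on $[0,T)\times(y_*,\infty)$. For $i\ge j$, it equals $W_i$ on $[0,t_j]\times[y_{i+1},y_i]$. By (b), $V(\cdot,y)$ converges in $C^1([0,t_j])$ as $y\downarrow y_*$, and
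\begin{equation}\label{trace}
\|V(\cdot,y_*)-V_j(\cdot,y_j)\|_{C^1([0,t_j])}\le\sum_{i\ge j}e_i .
\end{equation}
We set $B=0$ for $y\le y_*$. Then $|B|\le\eps$, and $B$ is continuous by \eqref{diverge}.

Let $\varphi,\psi,\varrho$ be the traces of $F,G,r$ at $y_*$. We check the hypotheses of Lemma \ref{lem-left} with $\eps'=C\eps$. The hypothesis $(\mathcal H1)$ follows from \eqref{ind} and \eqref{trace}. On $[t_j,t_{j+1}]$, we use \eqref{trace} with the index $j+1$, whose right-hand side is at most $d_j/4\le\eps r_j/4$. Together with (ii), (iii) and (d), it gives on this interval
\begin{equation}\label{window}
|\varrho-r_j|\le2\eps r_j,\qquad |\psi'|\le\frac{3\eps r_j}{\tau_j},\qquad 0\le\varphi(t_{j+1})-\varphi(t_j)\le4d_j .
\end{equation}
Now $(\mathcal H2)$ follows from \eqref{time}, \eqref{cost}, \eqref{window} and $(\mathcal H1)$. The hypothesis $(\mathcal H3)$ is clear if $\kappa=-1$, since $\varrho$ is then bounded. If $\kappa=1$, it follows from $\sum r_j^N\tau_j=\sum\ell_j<\infty$.

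For $T'<T$, the functions $V$ and $V_t$ are bounded on $[0,T']\times[y_*,\infty)$. The function $r$ is bounded below there, because it is continuous, positive, and equal to $1$ for large $y$. By \eqref{ur}, $V_y$ is bounded as well.

\smallskip
{\bf Step D} (Conclusion): We use Lemma \ref{lem-left} to extend $V$ to $y\le y_*$. The traces agree at $y_*$, so we obtain a shock-free solution on $[0,T)$. We put the origin of $m$ and $x$ at the particle $y_*$ at time $0$.

At $t=0$, we have $V=(0,1)$ for $y\ge y_*$, while $B=0$ and $V=(F/2,1+F/2)$ for $y\le y_*$. This gives all the stated properties of $U_0$, except for the Sobolev regularity. For the latter, we apply the inequality $\|h\|_{W^{\nu,1}}\le C_\nu\|h\|_{L^1}^{1-\nu}\|h\|_{W^{1,1}}^\nu$ to each layer. By (a),
\[
\|B\|_{W^{\nu,1}}\le C_\nu\sum_j\ell_j^{1-\nu}(2+\TV B_{n_j})^\nu<\infty .
\]
This property is preserved by the bi-Lipschitz change of variables $y\mapsto x$.

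By \eqref{diverge} and \eqref{window}, $\varrho(t)^\kappa\to\infty$ as $t\to T$. The velocity of the particle $y_*$ is $\varphi+1-\varrho$. It is integrable on $(0,T)$ by $(\mathcal H3)$, and it tends to $-\infty$ if $\kappa=1$. Together with \eqref{phys}, this proves (2).

Let $U$ be a bounded entropy solution with the same datum. In Lemma \ref{lem-rel}, we have $\mathcal E(0)=0$ for every $L$. Hence $\rho>0$ and $U(t,x)=\hat U(t,m(t,x))$ a.e., for $t<\min(\tau,1)$. By \eqref{mass}, the inverse of $m(t,\cdot)$ satisfies $dx=\hat v\,dm+\hat u\,dt$. So $U$ is the Eulerian form of $\hat U$, which proves (3).
\end{proof}

\begin{remark}
The waves of the $j$-th step have relative amplitude of order $\delta_{n_j}$, and they would eventually form shocks. They do not, because by \eqref{time} they only live for a time $3\tau_j$. The total variation of $s_0$ is infinite, as it must be in view of \cite{CYZ}, but only in the neighborhood of a single point.
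\end{remark}

\section{Non-existence of bounded entropy solutions}\label{sec-non}

In this section, as an application of Theorem \ref{thm-main}, we show that the failure of boundedness is generic and instantaneous. The set $\mathcal X=C([0,1];\mathcal V)$ is open in a Banach space, so it is a Baire space.

\begin{theorem}\label{thm-generic}
Let $\gamma>1$. There is a dense $G_\delta$ subset of $\mathcal X$ whose elements $U_0$ have the following property. For every $\tau>0$ and every nonempty open interval $I\subset(0,1)$, there is no bounded entropy solution on $[0,\tau)\times I$ with datum $U_0$.
\end{theorem}

\begin{proof}
Let $M$ be a positive integer, and let $I$ have rational endpoints. Denote by $\mathcal F_{M,I}$ the set of data which have an entropy solution on $[0,1/M)\times I$ bounded by $M$. It is enough to show that $\mathcal F_{M,I}$ is nowhere dense.

Let $\mathcal O\subset\mathcal X$ be open and nonempty. It contains a datum $U^\flat$ which is equal to a constant $\bar U$ on some open interval $J\subset I$. It also contains the closed ball of some radius $\eps$ around $U^\flat$. After a translation, we assume that $0\in J$.

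Let $\hat U$ be the solution of Theorem \ref{thm-main} for $\bar U$, $\eps$ and $\kappa=1$. There are $T'<1$ and a bounded, nonempty open set $\Omega\subset(0,T')\times\bbr$, in the variables $(t,m)$, on which $\hat\rho\ge2M$. Let $\Lambda$ be as in Lemma \ref{lem-rel}. We choose $L$ so large that $\overline\Omega\subset\{|m|<L-\Lambda t\}$, and that $\hat U(0,m)=\bar U$ for $|m|\ge L$.

We now dilate $\hat U$, $T'$, $\Omega$ and $L$ by a small factor, and keep the same notation. This does not change $\Lambda$. We can thus arrange that $T'<1/M$, and that the initial interval $\{|m|\le L\}$ lies in $J$, at distance greater than $MT'$ from its endpoints. Let $U^\sharp\in\mathcal O$ be equal to the datum of $\hat U$ on $J$, and to $U^\flat$ elsewhere.

Suppose that $U_0\in\mathcal F_{M,I}$ is close to $U^\sharp$, and let $U$ be a corresponding solution. Then Lemma \ref{lem-rel} applies. At the points where $\rho>0$ and $(t,m(t,x))\in\Omega$, we have $v\ge2\hat v$. Since $\rho\,dx=dm$, we get
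\[
0<\Phi(2)\iint_\Omega\chi\,\hat\theta\,dm\,dt\le\int_0^{T'}\mathcal E(t)\,dt\le CT'\mathcal E(0).
\]
The left-hand side and $C$ do not depend on $U_0$. On the other hand, $\mathcal E(0)\to0$ as $U_0\to U^\sharp$ uniformly, by the continuity of $\hat U(0,\cdot)$. Hence a neighborhood of $U^\sharp$ is disjoint from $\mathcal F_{M,I}$.
\end{proof}

\begin{corollary}\label{cor}
Let $\gamma>1$, $\bar U\in\mathcal V$ and $\eps>0$.
\begin{itemize}
\item[(1)] There is a continuous perturbation of $\bar U$, of size at most $\eps$ in $L^\infty$, which has no bounded entropy solution on any time interval. It can be taken either compactly supported or periodic. Likewise, any entropic shock has a compactly supported perturbation with this property.
\item[(2)] For any $M$ and $k$, there are $\tau>0$ and a datum with $U_0-\bar U\in C_c^\infty(\bbr)$ and $\|U_0-\bar U\|_{C^k}\le\eps$, which has no entropy solution on $[0,\tau)\times\bbr$ bounded by $M$.
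\end{itemize}
\end{corollary}

\begin{proof}
For (1), we take a datum of Theorem \ref{thm-generic} close to the constant state. We place it on an interval where the background is constant, and extend the perturbation continuously.

For (2), we take $I=(0,1)$. Since $\mathcal F_{M,I}$ is nowhere dense, its complement contains a smooth datum arbitrarily close to $\bar U$. We extend it to a smooth, compactly supported perturbation of size at most $\eps$. A dilation by a large factor then makes its first $k$ derivatives small.
\end{proof}

\begin{remark}
Two questions are not settled by these results. We do not exclude entropy solutions which are unbounded. We also do not decide whether a single datum which is smooth, or has finite total variation, can lead to implosion or cavitation in finite time. For the present mechanism to operate in that case, the layers would have to be created by shocks.
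\end{remark}

\section{Appendix}

We prove Lemma \ref{lem-rel}. Since $|m_t|\le Mm_x$, the level sets of $m$ move with speed at most $M$. So, for $t\le T'$, the function $\chi(t,m(t,x))$ is supported in a fixed compact subset of $I$, and the range of $m(t,\cdot)$ contains $[-L,L]$. The map $m(t,\cdot)$ sends $\rho\,dx$ to $dm$. Note also that
\begin{equation}\label{cutoff}
\chi_t+\Lambda|\chi_m|\le0 .
\end{equation}

Let $\xi(t,m)$ be smooth and supported in the support of $\chi$. We use $\xi(t,m(t,x))$ as a Lipschitz test function. By \eqref{mass}, the following relations hold in the sense of distributions on $[0,T')$, with the natural initial values:
\begin{equation}\label{five}
\begin{gathered}
\frac d{dt}\int\rho\,\xi=\int\rho\,\xi_t,\qquad\quad \frac d{dt}\int\xi=\int(\xi_t-\rho u\,\xi_m),\\
\frac d{dt}\int\rho u\,\xi=\int\rho\,(u\xi_t+p\xi_m),\qquad \frac d{dt}\int\rho E\,\xi=\int\rho\,(E\xi_t+pu\xi_m),\\
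\frac d{dt}\int\rho s\,\xi\ge\int\rho s\,\xi_t\quad\mbox{if }\xi\ge0 .
\end{gathered}
\end{equation}
All integrals are with respect to $x$. With $\hat g=\frac{\hat\theta}{\gamma-1}+\hat p\hat v-\hat\theta\hat s$, the integrand of $\mathcal E$ is
\[
\chi\Big(\rho\big(\tfrac12\hat u^2-\hat g\big)+\hat p-\hat u\,\rho u+\rho E-\hat\theta\,\rho s\Big).
\]
We therefore apply the five relations in \eqref{five} with $\xi$ equal to $\chi$ times mollifications of $\frac12\hat u^2-\hat g$, $\hat p$, $\hat u$, $1$ and $\hat\theta$, respectively.

All these functions are Lipschitz in $t$. Among them, only $\hat p$ and $\hat u$ are differentiated in $m$, and they are Lipschitz. Thus the derivatives which occur converge boundedly a.e. in $(t,m)$, and hence a.e. on $\{\rho>0\}$. The only term which does not vanish on $\{\rho=0\}$ is $\int\xi_t$ in the second relation. Since $\chi_t\le0$, its contribution from that set is at most $C\int_{\{\rho=0\}}\chi\hat p$.

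By \eqref{lag} and $\hat s_t=0$, we have
\[
\hat u_t=-\hat p_m,\qquad \hat p_t=-\frac{\gamma\hat p}{\hat v}\hat u_m,\qquad \hat\theta_t=-(\gamma-1)\hat p\,\hat u_m,\qquad \hat g_t=\hat v\hat p_t-\hat s\hat\theta_t .
\]
Using also $\int\rho\,(\chi\hat p\hat u)_m\,dx=0$, we obtain in the limit
\begin{equation}\label{relineq}
\frac{d\mathcal E}{dt}\le\int_{\{\rho>0\}}\rho\Big(\chi_t\,\eta(U|\hat U)+\chi_m(p-\hat p)(u-\hat u)-\chi\,\hat u_m\,p(U|\hat U)\Big)+C\int_{\{\rho=0\}}\chi\hat p,
\end{equation}
where
\[
p(U|\hat U)=p-\hat p+\frac{\gamma\hat p}{\hat v}(v-\hat v)-(\gamma-1)\hat p\,(s-\hat s)
\]
is the first-order Taylor remainder of $p$ as a function of $(v,s)$.

We claim that
\[
(p-\hat p)^2+|p(U|\hat U)|\le C_1\,\eta(U|\hat U),
\]
where $C_1$ depends only on $\gamma$, $M$ and the range of $\hat U$. If $v/\hat v$ and $\theta/\hat\theta$ both lie in $[\frac12,2]$, this follows from Taylor's formula. Otherwise $\eta(U|\hat U)\ge c\,(1+v+|s|)$, while $p\le M^2$, and the claim follows again.

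Consequently, $|(p-\hat p)(u-\hat u)|\le\Lambda\,\eta(U|\hat U)$ with $\Lambda=\sqrt{2C_1}$. By \eqref{cutoff}, the sum of the first two terms in \eqref{relineq} is nonpositive. Since $\hat u_m$ is bounded, we get $d\mathcal E/dt\le C\mathcal E$, and Gronwall's lemma concludes the proof. \qed

\end{document}
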